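\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fn{\mathfrak n}
\def\fa{\mathfrak a}
\def\fz{\mathfrak z}

\begin{document}

\title[Representations and their rank at infinity]
{Representations of quasiprojective groups\\ and their rank at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

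\begin{abstract}
Loray, Pereira and Touzet proved that a Zariski dense rank two representation of a quasiprojective fundamental group comes from a curve unless it is quasi-unipotent at infinity. We extend their theorem to every rank, with the exact dimension of the base. For a Zariski dense representation in a simple group which is not quasi-unipotent at infinity, the least dimension of a variety through which it factors is equal to the largest number of boundary components which pass through one point and have independent monodromy eigenvalues. We deduce this from a formula which holds for all complex linear representations, whatever their Zariski closure. We give applications to the cohomology of local systems and to transversely projective foliations of any codimension. The proofs use no harmonic maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

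Let $X$ be a connected complex projective manifold, $D$ a simple normal crossing divisor, and $V$ a complex local system of rank $n$ on $X^\circ=X-D$. For $x\in X$ let $J(x)$ be the set of components of $D$ through $x$. If $B_x$ is a small polydisk centered at $x$, the fundamental group of $B_x^\circ=B_x-D$ is $\Z^{J(x)}$. The joint eigenvalues of its action on $V$ form a homomorphism
\[
\lambda_x=(\lambda_{x,1},\dots,\lambda_{x,n}):\Z^{J(x)}\longrightarrow(\C^*)^n .
\]
Let $r_x(V)$ be the rank of its image as an abelian group. We call
\[
r(V)=\max_{x\in X}r_x(V)
\]
the {\bf rank at infinity} of $V$. It vanishes exactly when $V$ is quasi-unipotent at infinity, and it does not depend on the compactification (Lemma \ref{L:functorial}).

By a {\bf fibration} we mean a dominant rational map $f:X\dashrightarrow S$ with irreducible general fiber. The {\bf essential dimension} $\ed(V)$ is the least dimension of the base of a fibration such that $V$ has finite monodromy on the general fiber. In other words, it is the dimension of the Shafarevich variety of $V$.

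The first invariant is local and the second is global. The inequality $r(V)\le\ed(V)$ is elementary. This paper is about the reverse inequality.

\subsection{Representations in simple groups}
The structure theorem for transversely projective foliations in \cite{LPT} relies on the following complement to the classification of Corlette and Simpson \cite{CS}.

\begin{thm}[{\cite[Theorem A]{LPT}}]\label{T:LPT}
If $\rho:\pi_1(X^\circ)\to\mathrm{SL}_2(\C)$ has Zariski dense image and is not quasi-unipotent at infinity, then its projectivization factors through a morphism from $X^\circ$ to an orbicurve.
\end{thm}

As in \cite{LPT}, a simple algebraic group is connected and has trivial center. Given a representation $\rho:\pi_1(X^\circ)\to G$, we denote $G$-modules and their associated local systems by the same letter. This applies in particular to $\fg=\Lie G$.

\begin{THM}\label{THM:A}
Let $G$ be a simple complex algebraic group, and let $\rho:\pi_1(X^\circ)\to G$ be a Zariski dense representation which is not quasi-unipotent at infinity. Set $r=r(\fg)$. Then $r\le\rank G$, and there are a dense Zariski open set $U\subset X^\circ$, a morphism $f:U\to S$ onto a smooth variety of dimension $r$, and a representation $\rho_S:\pi_1(S)\to G$ such that
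\[
\rho\vert_{\pi_1(U)}=\rho_S\circ f_* .
\]
There is no such factorization with $\dim S<r$. When $r=1$, the representation factors through a morphism from $X^\circ$ to an orbicurve.
\end{THM}

For $G=\mathrm{PSL}_2(\C)$ this gives Theorem \ref{T:LPT}. In any rank, $\rho$ comes from a curve as soon as the components of $D$ along which it is not quasi-unipotent are pairwise disjoint. For $G=\mathrm{PGL}_n(\C)$ all values $1\le r\le n-1$ occur (Example \ref{E:Burau}).

Factorization through varieties of dimension at most $\rank G$, for Zariski dense representations in simple groups which are non-rigid or $p$-adically unbounded, goes back to Zuo \cite{Zuo}, Katzarkov \cite{Katzarkov} and Jost--Zuo \cite{JZ}, who use harmonic maps. We claim no novelty for a bound of that kind. More recently, Shafarevich morphisms have been constructed for quasiprojective varieties \cite{DYK,BBT}, and their bases have been shown to be hyperbolic in the semisimple case \cite{CDY}. The new point in Theorem \ref{THM:A} is that the dimension is determined exactly, by the eigenvalues at one point of the boundary. The next theorem also removes every assumption on the Zariski closure.

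\subsection{Arbitrary linear representations}
Let $\rho$ be any complex linear representation of $\pi_1(X^\circ)$, and let $G$ be the Zariski closure of its image. It need not be connected or reductive. For a small loop $\gamma$ around a component of $D$, let $T_\gamma$ be the identity component of the algebraic group generated by the semisimple part of $\rho(\gamma)$. The conjugates of the tori $T_\gamma$ generate a closed connected normal subgroup $N$ of $G$. It is the smallest closed normal subgroup modulo which $\rho$ is quasi-unipotent at infinity. Set $\fn=\Lie N$.

\begin{THM}\label{THM:B}
For every complex linear representation of $\pi_1(X^\circ)$,
\[
\ed(\fn)=r(\fn)=r(\fg)\le\rank G .
\]
\end{THM}

Thus there is a fibration with base of dimension $r(\fg)$ such that the connected monodromy group of the general fiber centralizes $N$, and no base of smaller dimension has this property. Working with $\fn$ discards the quasi-unipotent quotient and the center. Examples \ref{E:Shimura} and \ref{E:flat} show that both must be discarded.

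We record two consequences. The first makes Theorem \ref{THM:A} uniform, and extends the factorization to eigenvalues of large finite order.

\begin{COR}\label{COR:C}
Fix $(X,D)$ and a simple group $G$. Let $e$ be the largest number of components of $D$ through a point. There are an integer $M\ge1$ and finitely many fibrations on $X$, with bases of dimension at most $\min(e,\rank G)$, having the following property. A Zariski dense representation $\pi_1(X^\circ)\to G$ factors through one of these fibrations, unless all the eigenvalues on $\fg$ of its local monodromies are $M$-th roots of unity.
\end{COR}

The second concerns affine representations. In rank one it is contained in the theorems of Arapura \cite{Arapura} and of Artal Bartolo, Cogolludo and Matei \cite{ACM}, which are behind the affine case of \cite[Corollary B]{LPT}.

\begin{COR}\label{COR:D}
Let $V$ be an irreducible local system on $X^\circ$ which is not quasi-unipotent at infinity. If $H^1(X^\circ,V)\ne0$, then $\ed(V)=r(V)\le\rank V$.
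\end{COR}

\subsection{Transversely projective foliations}
A flat meromorphic $\mathfrak{sl}_{q+1}$-connection on $X\times\C^{q+1}$ induces a codimension $q$ foliation $\mathcal H$ on $X\times\P^q$. We call {\bf Riccati foliation} any foliation defined in this way by a flat connection on a $\P^q$-bundle. A codimension $q$ foliation $\mathcal F$ on $X$ is {\bf transversely projective} if $\mathcal F=\sigma^*\mathcal H$ for a rational section $\sigma$ which is generically transverse to $\mathcal H$. After blowing up, we can assume that the poles of the connection lie in $D$.

\begin{THM}\label{THM:E}
Let $\mathcal F=\sigma^*\mathcal H$ be a transversely projective foliation of codimension $q$. Suppose that $\mathcal H$ has regular singularities and that the Zariski closure $G\subset\mathrm{PGL}_{q+1}(\C)$ of its monodromy is simple. Then one of the following holds.
\begin{enumerate}
\item The monodromy is quasi-unipotent at infinity.
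\item The foliations $\mathcal H$ and $\mathcal F$ are rational pull-backs of a Riccati foliation over a variety of dimension $r(\fg)\le q$. Moreover, $\mathcal H$ is not induced by a Riccati foliation over a variety of smaller dimension.
\end{enumerate}
\end{THM}

Two parts of the rank two picture are not extended here. We do not treat irregular singularities, and we do not classify quasi-unipotent representations.

\subsection{Structure of the paper}
The proof of Theorem \ref{T:LPT} finds a boundary divisor with small monodromy, multiplies it in a finite covering by Malcev's theorem, and applies Totaro's criterion \cite{Totaro} for the existence of a fibration over a curve. We follow the same plan, with the divisor replaced by an intersection of several divisors.

Section \ref{S:integrals} proves the required analogue of Totaro's criterion. Section \ref{S:divisors} uses $p$-curvature to assemble the local eigenvalues into numerically trivial divisors on a ramified covering. Section \ref{S:local} shows that the monodromy is small near a suitable intersection. Section \ref{S:structure} contains the proofs of the results stated above, and Section \ref{S:examples} gives examples.

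\section{Existence of first integrals}\label{S:integrals}

Let $Y$ be a connected projective manifold of dimension $d$. Let $E$ be a numerically trivial divisor on $Y$, that is, a divisor with zero class in $H^2(Y,\R)$. The line bundle $\mathcal O_Y(E)$ has a flat Hermitian metric, which is unique up to a constant. Let $u_E$ be the norm of its canonical meromorphic section. Then
\[
\omega_E=\partial\log u_E^2
\]
is a closed logarithmic $1$-form with residue divisor $E$. The map $E\mapsto\omega_E$ is additive and commutes with pull-backs. These are the forms used by Pereira \cite{Pereira} in his proof of Totaro's criterion.

A {\bf first integral} of a family of rational $1$-forms is a rational function whose differential lies in their span over $\C(Y)$. We write $E=E^+-E^-$, where $E^+$ and $E^-$ are effective and have no common component.

\begin{thm}\label{T:connected}
Let $F_1,\dots,F_k$, with $k\ge1$, be numerically trivial divisors on $Y$. Suppose that $F_i^+$ and $F_i^-$ have disjoint supports for each $i$, and that $\omega_{F_1}\wedge\dots\wedge\omega_{F_k}\ne0$. Then
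\[
Z=|F_1^+|\cap\dots\cap|F_k^+|
\]
is nonempty. If $Z$ is not connected, then the forms $\omega_{F_1},\dots,\omega_{F_k}$ have a nonconstant first integral.
\end{thm}

\begin{proof}
Write $u_i=u_{F_i}$ and $\omega_i=\omega_{F_i}$. Let $\sigma_i$ be the canonical section of $L_i=\mathcal O_Y(F_i^+)$. For $I\subset\{1,\dots,k\}$ let $L_I$, $\sigma_I$ and $\omega_I$ be the corresponding tensor and exterior products. Fix a K\"ahler form $\kappa$.

Since $F_i^+$ and $F_i^-$ are disjoint, the formula $|\sigma_i|^2=u_i^2/(1+u_i^2)$ defines a smooth metric on $L_i$. Its Chern connection $\nabla=\nabla'+\bar\partial$ and its curvature $\Theta_i$ satisfy
\begin{equation}\label{E:curvature}
\nabla'\sigma_i=\frac{\omega_i}{1+u_i^2}\otimes\sigma_i,\qquad
\Theta_i=\frac{u_i^2}{(1+u_i^2)^2}\,\omega_i\wedge\overline{\omega_i}.
\end{equation}
It follows that
\begin{equation}\label{E:mass}
\int_Y\prod_{i\in I}c_1(L_i)\cdot\kappa^{d-|I|}>0\quad\text{for every }I.
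\end{equation}
In particular the top Chern class of $\bigoplus L_i$ is nonzero. Hence the section $(\sigma_1,\dots,\sigma_k)$ has a zero, and $Z\ne\emptyset$. From now on assume that $Z$ is not connected.

\smallskip
{\it A nonzero cohomology class.}
Let $K$ be the Koszul complex of $(\sigma_1,\dots,\sigma_k)$, with $K^{-j}=\bigoplus_{|I|=j}L_I^{-1}$. It is exact outside $Z$. If the $W_a$ are disjoint open neighborhoods of the connected components $Z_a$ of $Z$, we therefore have
\[
\mathbb H^0(Y,K)=\bigoplus_a\mathbb H^0(W_a,K).
\]
Each summand is nonzero, because the composition of morphisms of complexes $\mathcal O_Y\to K\to\mathcal O_Z$ sends $1\in H^0(W_a,\mathcal O_Y)$ to $1\in H^0(Z_a,\mathcal O_Z)$. Thus
\[
2\le\dim\mathbb H^0(Y,K)\le\sum_I h^{|I|}(Y,L_I^{-1}).
\]
The empty set contributes $1$ to the sum. So there are a subset $I$ with $j=|I|\ge1$ and a nonzero $\bar\partial$-harmonic $(0,j)$-form $\alpha$ with values in $L_I^{-1}$.

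\smallskip
{\it A first integral.}
We use the Bochner argument which underlies the hard Lefschetz theorem for semipositive line bundles, see \cite{DPS}. At a point of $Y$, choose a unitary coframe $dz_1,\dots,dz_d$ which diagonalizes the curvature of $L_I$, with eigenvalues $c_1,\dots,c_d\ge0$. Write $\alpha=\sum_{|A|=j}\alpha_A\,d\bar z_A$. The Bochner--Kodaira--Nakano identity \cite[Chapter VII]{Demailly} gives
\[
0=\|\nabla'\alpha\|^2+\int_Y\sum_A\Big(\sum_{l\notin A}c_l\Big)|\alpha_A|^2\,dV .
\]
Both terms must vanish. By (\ref{E:curvature}), at a general point exactly $j$ of the $c_l$ are positive, and the corresponding $dz_l$ span the same space as the $\omega_i$ with $i\in I$. Hence $\alpha$ is a multiple of $\overline{\omega_I}$ at such a point.

The metric identifies the conjugate of $L_I^{-1}$ with $L_I$, compatibly with the Chern connections. So $s=\overline\alpha$ is an $L_I$-valued $(j,0)$-form with $\bar\partial s=0$ and $\nabla's=0$. Being holomorphic and proportional to $\omega_I$, it can be written $s=g\,\omega_I\otimes\sigma_I$ with $g\in\C(Y)^*$. By (\ref{E:curvature}), the equation $\nabla's=0$ reads $dg\wedge\omega_I=0$. Thus $g$ is a first integral.

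\smallskip
{\it The first integral is not constant.}
Suppose that it is. Then $\omega_I\otimes\sigma_I$ is holomorphic, so its norm is bounded. Compute (\ref{E:mass}) with the metrics obtained by replacing each $u_i$ by $tu_i$, where $0<t\le1$. Up to a constant factor, the integrand is
\[
|\omega_I|^2\prod_{i\in I}\frac{t^2u_i^2}{(1+t^2u_i^2)^2}\ \le\ |\omega_I|^2\prod_{i\in I}\frac{u_i^2}{1+u_i^2}=|\omega_I\otimes\sigma_I|^2 .
\]
It tends to zero almost everywhere as $t\to0$. By dominated convergence the integral tends to zero. But the integral is positive and independent of $t$, a contradiction.
\end{proof}

\section{Eigenvalues and divisors}\label{S:divisors}

\subsection{Local monodromy}
A {\bf pair} $(X,D)$ consists of a connected projective manifold and a simple normal crossing divisor. For $W\subset X$ we write $W^\circ=W-D$. A morphism of pairs $g:(X',D')\to(X,D)$ is a morphism such that $g(X'^\circ)\subset X^\circ$. If $g(x')=x$, it induces a homomorphism $g_*:\Z^{J(x')}\to\Z^{J(x)}$ with matrix $(\ord_{D'_i}g^*D_j)$. The eigenvalues of $g^*V$ at $x'$ are given by $\lambda_x\circ g_*$.

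For a divisor $E$ supported on $D$ and for $\gamma\in\Z^{J(x)}$, set
\[
\tau_{x,E}(\gamma)=\sum_{j\in J(x)}\gamma_j\ord_{D_j}E,\qquad
v_\gamma=\sum_{j\in J(x)}\gamma_j\,x_j\frac{\partial}{\partial x_j}\in T_X(-\log D)\vert_x ,
\]
where $D_j=\{x_j=0\}$ in local coordinates. We have $\tau_{x',g^*E}=\tau_{x,E}\circ g_*$ and $dg(v_\gamma)=v_{g_*\gamma}$. If $\eta$ is a logarithmic $1$-form with residue divisor $E$, possibly with complex coefficients, then $\eta(v_\gamma)=\tau_{x,E}(\gamma)$.

We will use the following standard facts without further comment. Restriction to a dense Zariski open subset of a smooth variety does not change monodromy groups. A fibration is topologically locally trivial, with connected fibers, between suitable Zariski open sets. Hence the monodromy group of its general fiber is normal in the global monodromy group. If it is trivial, the representation descends to an open subset of the base.

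\begin{lemma}\label{L:functorial}
If $g:(X',D')\to(X,D)$ is a surjective morphism of pairs, then $r(g^*V)=r(V)$.
\end{lemma}
\begin{proof}
The inequality $r(g^*V)\le r(V)$ is clear. Fix $x\in X$ and let $\gamma\in\Z^{J(x)}$ have positive entries. Take a general arc $c(t)$ centered at $x$ with orders of contact $\gamma$ along $D$. Since $g$ is proper and surjective, $c(t^m)$ lifts, for some $m\ge1$, to an arc which is not contained in $D'$. Thus $m\gamma\in g_*\Z^{J(x')}$ for some $x'\in g^{-1}(x)$. There are only finitely many subgroups $g_*\Z^{J(x')}$, so one of them has finite index. For that $x'$ we have $r_{x'}(g^*V)=r_x(V)$.
\end{proof}

\begin{lemma}\label{L:lower}
For every local system $V$ we have $r(V)\le\ed(V)$.
\end{lemma}
\begin{proof}
Let $X\dashrightarrow S$ be a fibration such that $V$ has finite monodromy on the general fiber. By Selberg's lemma, the monodromy group becomes torsion free on a finite \'etale covering of $X^\circ$. Take the Stein factorization of the induced map to $S$. The pull-back of $V$ is trivial on its general fiber, so it descends. After choosing models, we obtain surjective morphisms of pairs $g:(X',D')\to(X,D)$ and $f:(X',D')\to(S',\Delta)$ with $\dim S'=\dim S$, and a local system $V'$ on $S'-\Delta$ with $g^*V=f^*V'$. Lemma \ref{L:functorial} gives $r(V)=r(V')\le\dim S$.
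\end{proof}

\subsection{Splittings}
Let $V$ be a local system of rank $n$ on $Y^\circ$, where $(Y,D_Y)$ is a pair, and let $\ell:\C^*\to\Q$ be a homomorphism of abstract groups. An {\bf $\ell$-splitting} of $V$ is a family $E_1,\dots,E_n$ of numerically trivial divisors supported on $D_Y$ such that, for every $y\in Y$,
\[
\{\tau_{y,E_1},\dots,\tau_{y,E_n}\}=\{\ell\circ\lambda_{y,1},\dots,\ell\circ\lambda_{y,n}\}
\]
as multisets of linear forms on $\Z^{J(y)}$. The pull-back of an $\ell$-splitting by a morphism of pairs is an $\ell$-splitting.

\begin{prop}\label{P:splitting}
Let $V_1,\dots,V_m$ be local systems on $X^\circ$, and suppose that $\lambda_0\in\C^*$ is not a root of unity. There are a homomorphism $\ell:\C^*\to\Q$ with $\ell(\lambda_0)\ne0$ and a generically finite surjective morphism of pairs $\pi:(Y,D_Y)\to(X,D)$ such that each $\pi^*V_c$ has an $\ell$-splitting.
\end{prop}

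The variety $Y$ is a spectral covering, as in the works quoted in the introduction. We obtain it from the $p$-curvature instead of a harmonic map. The computation of residues is the one in Katz's proof of the local monodromy theorem \cite{Katz}, and the descent of the characteristic polynomial is as in \cite{LP}.

\begin{proof}
Let $(\mathcal E_c,\nabla_c)$ be the Deligne extension of $V_c$ \cite{Deligne}. It is an algebraic flat logarithmic connection on $X$, of rank $n_c$. In a local analytic frame it has the form $d+\sum R_j\,dx_j/x_j$, with constant commuting matrices $R_j$.

A {\it stratum} is a connected component $\Sigma$ of an intersection $\bigcap_{j\in J}D_j$. Along $\Sigma$ we have
\[
\det\Big(T-\sum_{j\in J}\gamma_jR_j\Big)=\prod_{i=1}^{n_c}\big(T-a_{\Sigma,c,i}(\gamma)\big)
\]
for homomorphisms $a_{\Sigma,c,i}:\Z^J\to\C$. The joint eigenvalues of the monodromy are the $\exp(-2\pi\sqrt{-1}\,a_{\Sigma,c,i})$. Choose $\alpha_0$ with $\exp(-2\pi\sqrt{-1}\,\alpha_0)=\lambda_0$. It is irrational. Let $\Lambda\subset\C$ be the group generated by $1$, $\alpha_0$ and the images of all the $a_{\Sigma,c,i}$. Choose a point $x_\Sigma$ on each stratum.

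Consider the following problem. Find a homomorphism $\phi:\Lambda\to\C$ and polynomials
\[
P_c=T^{n_c}+s_{c,1}T^{n_c-1}+\dots+s_{c,n_c},\qquad s_{c,j}\in H^0\big(X,\Sym^j\Omega^1_X(\log D)\big),
\]
subject to three conditions:
\begin{enumerate}
\item[(a)] $\phi(1)=0$ and $\phi(\alpha_0)\ne0$;
\item[(b)] at each $x_\Sigma$ we have $P_c(T,v_\gamma)=\prod_i\big(T-\phi(a_{\Sigma,c,i}(\gamma))\big)$, as polynomials in $T$ and the $\gamma_j$;
\item[(c)] at every geometric point of $X$, the polynomial $P_c(T,v)$ is a product of linear forms in $(T,v)$.
\end{enumerate}

\smallskip
{\it Reduction modulo $p$.}
All the data are defined over a finitely generated subring $A\subset\C$ containing $\Lambda$. After localizing $A$, we can assume that the model of $(X,D)$ is smooth with relative normal crossings. We can also assume that the modules of symmetric logarithmic differentials above are free and commute with base change. The solutions of (a)--(c) in the fibers then form a constructible subset of an affine space over $A$. By Chevalley's theorem, there is a complex solution provided that there are solutions modulo a Zariski dense set of maximal ideals $\mathfrak m$.

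We use the ideals $\mathfrak m$ for which the class of $\alpha_0$ is not in the prime field $\mathbb F_p$ of $A/\mathfrak m$. They are Zariski dense. This is clear if $\alpha_0$ is transcendental. If $\alpha_0$ is algebraic, then $\Q(\alpha_0)\neq\Q$ has infinitely many primes of residue degree greater than one, by Chebotarev's theorem, and $\alpha_0$ generates the residue field at almost all of them.

Work modulo such an $\mathfrak m$, and drop the index $c$. In \'etale coordinates, $T_X(-\log D)$ has a commuting basis $(\delta_j)$, where $\delta_j$ is $x_j\partial_j$ or $\partial_j$. Accordingly $\delta_j^p$ is $\delta_j$ or $0$. The $p$-curvature
\[
\psi(\delta)=\nabla(\delta)^p-\nabla(\delta^p)
\]
is an $\mathcal O_X$-linear endomorphism of $\mathcal E$, and it is $p$-linear in $\delta$ \cite[\S5]{Katz}. The $\psi(\delta_j)$ commute with each other and with all the $\nabla(\delta_i)$. Hence the coefficients of $\det(T-\sum t_j\psi(\delta_j))$ are killed by all derivations, so they are $p$-th powers. Let $P(T,\sum t_j\delta_j)$ be the polynomial obtained by taking the $p$-th root of each coefficient. By $p$-linearity, $P$ does not depend on the basis, and its coefficients are global symmetric logarithmic differentials.

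Condition (c) holds because commuting matrices can be simultaneously triangularized. At $x_\Sigma$ we have $\psi(x_j\partial_j)=R_j^p-R_j$ for $j\in J$. So (b) holds for the additive map
\[
\phi(a)=(a^p-a)^{1/p}\in A/\mathfrak m .
\]
Condition (a) holds by the choice of $\mathfrak m$. Therefore our problem has a solution $(\phi,P_1,\dots,P_m)$ over $\C$.

\smallskip
{\it The spectral covering.}
The coefficients of $P_c(T,v_\gamma)$ are holomorphic functions on the compact connected manifold $\Sigma$. Hence (b) holds at every point of $\Sigma$. By (c) we can write $P_c=\prod_i(T-\eta_{c,i})$ over a finite extension of $\C(X)$. Let $\pi:Y\to X$ be a smooth projective model of this extension such that $D_Y=\pi^{-1}(D)$ has simple normal crossings.

The functions $\eta_{c,i}(\delta_j)$ are roots of monic polynomials with regular coefficients, so they are regular. Thus $\eta_{c,i}$ is a section of $\pi^*\Omega^1_X(\log D)$, and it defines a logarithmic $1$-form on $Y$. Its residue divisor has zero class in $H^2(Y,\C)$.

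Choose a $\Q$-linear map $\theta:\C\to\Q$ with $\theta(\phi(\alpha_0))\neq0$ and $\theta(\phi(\Lambda))\subset\Z$. Set
\[
\ell\big(\exp(-2\pi\sqrt{-1}\,a)\big)=\theta(\phi(a))\quad\text{for }a\in\Lambda .
\]
This is well defined by (a), and it extends to $\C^*$ because $\Q$ is divisible. Let $E_{c,i}$ be obtained by applying $\theta$ to the coefficients of the residue divisor of $\eta_{c,i}$. It is numerically trivial, since the classes of the components of $D_Y$ are rational.

Finally, let $y\in Y$, and let $\Sigma$ be the smallest stratum through $\pi(y)$. By (b) and unique factorization of polynomials, the linear forms $\gamma\mapsto\eta_{c,i}(v_\gamma)$ on $\Z^{J(y)}$ are, up to order, the forms $\phi\circ a_{\Sigma,c,i}\circ\pi_*$. Applying $\theta$, we see that the $E_{c,i}$ have integer coefficients and form an $\ell$-splitting of $\pi^*V_c$.
\end{proof}

\section{Monodromy near an intersection of divisors}\label{S:local}

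In this section $G$ is a complex linear algebraic group, and $V_1,\dots,V_m$ are the composition factors of the $G$-module $\fg$. We consider a pair $(Y,D_Y)$ and a representation $\rho:\pi_1(Y^\circ)\to G$, not necessarily Zariski dense. Let $H$ be the Zariski closure of its image.

A {\bf splitting of $\rho$} consists of one homomorphism $\ell$ and an $\ell$-splitting of each $V_c$. Fix a finite family of splittings of $\rho$, and list all their divisors as $E_1,\dots,E_n$. Write $\omega_i=\omega_{E_i}$. Let $k$ be the {\bf generic rank} of the family, that is, the dimension of the span of the $\omega_i$ over $\C(Y)$.

\begin{prop}\label{P:local}
Suppose that $E_1\ne0$ and that $E_1$ belongs to an $\ell$-splitting of $V_1$. Then $k\le r(\fg)$. Moreover, there are
\begin{itemize}
\item a birational morphism of pairs $\mu:Y'\to Y$ inducing an isomorphism $Y'^\circ\to Y^\circ$;
\item integral combinations $F_1,\dots,F_k$ of the $\mu^*E_i$ which satisfy the hypotheses of Theorem \ref{T:connected};
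\item an open neighborhood $W$ of $Z=\bigcap|F_j^+|$, all of whose components meet $Z$,
\end{itemize}
with the following property. For each component $W_0$ of $W$, and for a base point in $W_0^\circ$, there is a subspace $\fa$ of the Lie algebra of a torus of $H$ such that
\begin{enumerate}
\item $\fa$ acts nontrivially on $V_1$;
\item the centralizer $\fz$ of $\fa$ in $\fg$ is preserved by $\rho(\pi_1(W_0^\circ))$;
\item if the family consists of a single splitting, then $\dim\ad(\fa)=k$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in Y$ let $\tau_y=(\tau_{y,E_1},\dots,\tau_{y,E_n}):\R^{J(y)}\to\R^n$, and let $A_y$ be its image. There are only finitely many subspaces $A_y$. Since $\tau_{y,E_i}(\gamma)=\omega_i(v_\gamma)$, the dimension of $A_y$ is at most the rank at $y$ of the sections $\omega_i$ of $\Omega^1_Y(\log D_Y)$. Hence $\dim A_y\le k$.

\smallskip
{\it Choice of the divisors.}
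As $\omega_1\ne0$, we can number the other divisors so that $\omega_1\wedge\dots\wedge\omega_k\neq0$. Let $\xi_1,\dots,\xi_n$ be the coordinates of $\R^n$, and let $q:\R^n\to\R^k$ be the projection to the first $k$ of them. Consider the following finitely many proper subspaces of $\R^k$:
\begin{itemize}
\item the hyperplane $\{\xi_1=0\}$;
\item those $q(A_y)$ which differ from $\R^k$;
\item the subspaces $q(A_y\cap\ker\xi_i)$, for all $y$ and $i$ with $\xi_i\vert_{A_y}\ne0$.
\end{itemize}
Choose independent linear forms $b_1,\dots,b_k$ on $\R^k$, with integer coefficients, such that the open cone $C=\{b_1>0,\dots,b_k>0\}$ avoids all these subspaces. Set
\[
F_j=\mu^*b_j(E_1,\dots,E_k),
\]
where $\mu$ is a sequence of blow-ups over $D_Y$ which separates the positive and negative parts of these $k$ divisors. The hypotheses of Theorem \ref{T:connected} hold, so $Z$ is nonempty.

For $z\in Z$ let $\gamma_z=(1,\dots,1)\in\Z^{J(z)}$. The point $z$ lies on $F_j^+$ and not on $F_j^-$, so $\tau_{z,F_j}(\gamma_z)>0$ for all $j$. Let $y=\mu(z)$, and let $z'\in Z$ be close to $z$, possibly equal to it. Then $J(z')\subset J(z)$, and we can regard $\gamma_{z'}$ as an element of $\Z^{J(z)}$. The inequalities at $z'$ say that
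\[
q\big(\tau_y(\mu_*\gamma_{z'})\big)\in C .
\]
By the choice of $C$, we conclude that $\dim A_y=k$, that $\tau_{y,E_1}\ne0$, and that for every $i$
\begin{equation}\label{E:generic}
\tau_{y,E_i}(\mu_*\gamma_{z'})=0\iff\tau_{y,E_i}=0 .
\end{equation}
On $\Z^{J(y)}$ the map $\tau_y$ factors through the eigenvalue homomorphism $\lambda_y$ of $\fg$. Therefore $k\le r_y(\fg)$.

\smallskip
{\it The invariant subspace.}
For $z\in Z$, let $\fz_z\subset\fg$ be the sum of the generalized eigenspaces of $\gamma_z$ whose eigenvalues lie in $\ker\ell$. It is a local subsystem on $B_z^\circ$. The forms $\ell\circ\lambda_{y,i}$ are among the $\tau_{y,E_i}$. So (\ref{E:generic}) shows that, for all $z'\in Z$ close to $z$, the space $\fz_{z'}$ is the sum of the joint generalized eigenspaces of $\Z^{J(y)}$ for which $\ell\circ\lambda_{y,i}=0$. In particular $\fz_{z'}$ coincides with $\fz_z$ near $z'$.

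Thus the $\fz_z$ form a section over $Z$ of the sheaf on $Y'$ which assigns to an open set $O$ the set of local subsystems of $\fg\vert_{O^\circ}$. A section over a compact set extends to a neighborhood $W$. We discard the components of $W$ which do not meet $Z$.

\smallskip
{\it The subspace $\fa$.}
Take $z\in Z\cap W_0$ and a base point in $B_z^\circ$, and let $y=\mu(z)$. The semisimple parts $\rho(\gamma)_s$, for $\gamma\in\Z^{J(y)}$, generate a diagonalizable algebraic subgroup $T$ of $H$. If $X^*(T)$ is its group of characters, define
\[
h(\gamma)\in\Lie T=\Hom(X^*(T),\C),\qquad h(\gamma)(\chi)=\ell\big(\chi(\rho(\gamma)_s)\big).
\]
Let $\fa$ be the span of the $h(\gamma)$. On the joint generalized eigenspace of $\lambda_{y,i}$, the element $h(\gamma)$ acts as the scalar $\ell(\lambda_{y,i}(\gamma))$. So the centralizer of $\fa$ is $\fz_z$, which gives (2). Assertion (1) follows from $\tau_{y,E_1}\ne0$, and (3) from $\dim A_y=k$.
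\end{proof}

\begin{lemma}\label{L:lie}
Let $\fa$ and $\fz$ be as above, and let $\fh\subset\fg$ be a subspace with $[\fh,\fz]\subset\fz$. Then $[\fa,\fh]=0$. If moreover $\fh$ is an ideal, then $\fa\cap\fh$ is central in $\fg$.
\end{lemma}
\begin{proof}
Let $h\in\fa$. Since $h\in\fz$, we have $[h,\fh]\subset\fz$, so $\ad(h)^2\fh=0$. As $\ad(h)$ is semisimple, $[h,\fh]=0$. If $\fh$ is an ideal containing $h$, then $\ad(h)^2\fg\subset[h,\fh]=0$, and so $\ad(h)=0$.
\end{proof}

The {\bf monodromy algebra} of a fibration is the Lie algebra of the Zariski closure of the monodromy group of its general fiber. It is a local subsystem of $\fg$.

\begin{lemma}\label{L:fiber}
In the situation of Proposition \ref{P:local}, suppose that all the $\omega_i$ vanish on the general fiber of a fibration $Y\dashrightarrow B$ with monodromy algebra $\fh$. Then $[\fh,\fz]\subset\fz$ for some component $W_0$.
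\end{lemma}
\begin{proof}
The function $u=\max_ju_{F_j}:Y'\to[0,\infty]$ is continuous, and its zero set is $Z$. By compactness, $\{u<\varepsilon\}\subset W$ for some $\varepsilon>0$. This open set is nonempty, so it meets a general fiber. The function $u$ is constant on that fiber, since the forms $\omega_{F_j}$ vanish on it. Hence the fiber lies in a component $W_0$, and its monodromy preserves $\fz$.
\end{proof}

\section{Structure}\label{S:structure}

\subsection{Algebraicity of the leaves}
We keep the notation of Section \ref{S:local}.

\begin{prop}\label{P:algebraic}
Suppose that $H$ contains the identity component of $G$. For any finite family of splittings of $\rho$, of generic rank $k$, the field $\mathcal K$ of first integrals of $\omega_1,\dots,\omega_n$ has transcendence degree $k$. It defines a fibration on whose general fiber all the $\omega_i$ vanish.
\end{prop}

\begin{proof}
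Let $\mathcal D$ be the space of derivations of $\C(Y)$ annihilated by the $\omega_i$. The field $\mathcal K$ is the common kernel of the elements of $\mathcal D$, so it is algebraically closed in $\C(Y)$. After blowing up, it defines a fibration $Y\to B$ which is a morphism. Clearly $\dim B\le k$, with equality exactly when the $\omega_i$ vanish on the general fiber. Let $Y_b$ be a very general fiber.

We claim that the restrictions of the $\omega_i$ to $Y_b$ have no nonconstant first integral; compare \cite{Bonnet}. The derivations in $\mathcal D$ are $\mathcal K$-linear, so their common kernel on the field $\C(Y)\otimes_{\mathcal K}\overline{\mathcal K}$ is $\overline{\mathcal K}$. This is the claim for the geometric generic fiber. The existence of a nonconstant first integral of given degree is a constructible condition on $b$, and the claim follows.

Assume that $\dim B<k$. Then some $\omega_i\vert_{Y_b}$ is nonzero, so the divisor $E_i\vert_{Y_b}$ is nonzero. Apply Proposition \ref{P:local} to the pair $(Y_b,D_Y\cap Y_b)$ and the restricted splittings. We obtain $Y_b'$, divisors $F_j$, and $Z$, $W_0$, $\fa$, $\fz$. The forms $\omega_{F_j}$ have the same span as the restricted $\omega_i$.

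The monodromy algebra $\fh$ of $Y\to B$ contains $\fa$. It is normalized by $H$, so it is an ideal of $\fg$. If $\pi_1(Y_b^\circ)$ preserved $\fz$, then $\fa$ would be central by Lemma \ref{L:lie}, contrary to Proposition \ref{P:local}(1). So some $\gamma\in\pi_1(Y_b^\circ)$ does not preserve $\fz$.

We now use Malcev's argument. Complete a basis of $\fz$ to a basis of $\fg$. The matrices of $\pi_1(Y_b^\circ)$ have their entries in a finitely generated ring, and the matrix of $\gamma$ has a nonzero entry in its lower left block. Choose a maximal ideal which does not contain this entry. Its residue field is finite. The elements whose lower left block vanishes modulo this ideal form a proper subgroup of finite index of $\pi_1(Y_b^\circ)$, which contains the image of $\pi_1(W_0^\circ)$.

The corresponding connected covering of $Y_b^\circ$ has degree at least two and has a section over $W_0^\circ$. Extend it to a generically finite morphism $\nu:Y_b''\to Y_b'$ of projective manifolds. The set $\nu^{-1}(W_0^\circ)$ is disconnected. It is the complement of a nowhere dense analytic subset in the manifold $\nu^{-1}(W_0)$, which is therefore disconnected too. Each component of $\nu^{-1}(W_0)$ maps properly onto $W_0$, so it meets $\nu^{-1}(Z)$. Since $Z\cap W_0$ is open and closed in $Z$, the set $\nu^{-1}(Z)$ is disconnected.

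By Theorem \ref{T:connected}, the forms $\nu^*\omega_{F_j}$ have a nonconstant first integral. The coefficients of its minimal polynomial over $\C(Y_b)$ are first integrals of the $\omega_{F_j}$, and they are not all constant. This contradicts the claim.
\end{proof}

\subsection{Proof of Theorem \ref{THM:B}}
The connected normal subgroup $N$ acts trivially on $\fg/\fn$. So $\fg/\fn$ is quasi-unipotent at infinity, and $r(\fn)=r(\fg)$. By Lemma \ref{L:lower}, it is enough to find an integer $k$ such that
\[
\ed(\fn)\le k,\qquad k\le r(\fg),\qquad k\le\rank G .
\]

{\it The fibration.}
Let $V_1,\dots,V_m$ be the composition factors of $\fg$. Consider the eigenvalues on $\fg$ of the small loops around the components of $D$. For each such eigenvalue $\lambda_0$ which is not a root of unity, Proposition \ref{P:splitting} gives a splitting of $\rho$ with $\ell(\lambda_0)\ne0$, defined on a generically finite covering of $X$. Choose a finite Galois extension of $\C(X)$ containing the function fields of these coverings. Pull back the splittings by all the $\C(X)$-embeddings of these fields into the extension. On a suitable model $(Y,D_Y)$ we obtain a finite family of splittings whose forms $\omega_i$ are permuted by the Galois group.

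Let $k$ be the generic rank of this family. Proposition \ref{P:local} and Lemma \ref{L:functorial} give $k\le r(\fg)$.

The image of $\pi_1(Y^\circ)$ has finite index in $\pi_1(X^\circ)$, so Proposition \ref{P:algebraic} applies. The field $\mathcal K$ is stable under the Galois group, hence finite over $\mathcal K\cap\C(X)$. The latter field defines a fibration $f:X\dashrightarrow S$ with $\dim S=k$. The general fiber of the fibration defined by $\mathcal K$ is generically finite over a general fiber of $f$. So the two fibrations have the same monodromy algebra $\fh$, and $\fh$ is a $G$-submodule of $\fg$.

\smallskip
{\it The monodromy of the fibers.}
We claim that the local system $\fh$ on $X^\circ$ is quasi-unipotent at infinity. Suppose that it is not. Then one of its composition factors, say $V_1$, has an eigenvalue $\lambda_0$ of infinite order along a component of $D$. Along a component of $D_Y$ which dominates it, $V_1$ has an eigenvalue $\lambda_0^e$ with $e\ge1$. Our family contains an $\ell$-splitting of $V_1$ with $\ell(\lambda_0^e)\ne0$, and one of its divisors is therefore nonzero. Take this divisor as $E_1$ in Proposition \ref{P:local}. By Lemmas \ref{L:fiber} and \ref{L:lie}, for some $W_0$ the space $\fa$ acts trivially on $\fh$. It then acts trivially on $V_1$, contrary to Proposition \ref{P:local}(1). The claim follows.

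The claim means that the tori $T_\gamma$ act trivially on $\fh$. Their conjugates do too, because $\fh$ is a $G$-submodule. Hence $N$ commutes with the connected subgroup of $G$ with Lie algebra $\fh$. That subgroup therefore acts trivially on $\fn$, so $\fn$ has finite monodromy on the general fiber of $f$. This proves that $\ed(\fn)\le k$.

\smallskip
{\it The bound by the rank.}
Number the splittings of the family from $1$ to $s$. Let $k_a$ be the generic rank of the first $a$ of them, so that $k_0=0$ and $k_s=k$. Let $f_a$ be the fibration on $Y$ associated with these $a$ splittings by Proposition \ref{P:algebraic}. After blowing up, all the $f_a$ are morphisms. Their monodromy algebras form a decreasing sequence of ideals $\fh_a$ of $\fg$. Let $H_a$ be the corresponding connected algebraic subgroups.

Suppose that $\delta=k_a-k_{a-1}$ is positive, and restrict the $a$-th splitting to a general fiber of $f_{a-1}$. Its generic rank there is $\delta$, and its forms vanish on the fibers of $f_a$. Apply Proposition \ref{P:local} and Lemmas \ref{L:fiber} and \ref{L:lie} to this single splitting. They give a subspace $\fa$ of the Lie algebra of a torus of $H_{a-1}$ such that
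\[
\dim\ad(\fa)=\delta\quad\text{and}\quad\ad(\fa\cap\fh_a)=0 .
\]
The image of this torus in $H_{a-1}/H_a$ has dimension at least $\delta$. Hence
\[
k_a-k_{a-1}\le\rank H_{a-1}-\rank H_a .
\]
This also holds when $\delta=0$. Summing over $a$ gives $k\le\rank G$. \qed

\subsection{Proof of Theorem \ref{THM:A}}
The subgroup $N$ is nontrivial, so $N=G$. Theorem \ref{THM:B} gives $\ed(\fg)=r\le\rank G$. In particular, $\rho$ does not factor through a variety of dimension less than $r$.

Since $G$ acts faithfully on $\fg$, there is a fibration $f$ with base of dimension $r$ whose general fiber has finite monodromy group in $G$. This finite group is normalized by a Zariski dense subgroup. It is thus normal in $G$, hence trivial. So $\rho$ descends to a representation $\rho_S$ of the fundamental group of a smooth open subset $S$ of the base.

Suppose that $r=1$, and let $\overline S$ be the smooth completion of $S$. If $f:X^\circ\dashrightarrow\overline S$ had a point of indeterminacy, a resolution would contain a curve over that point which dominates $\overline S$. The pull-back of $\rho$ to this curve is trivial, so $\rho_S$ would have finite image. This is absurd, and $f$ is a morphism on $X^\circ$.

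Let $s\in f(X^\circ)-S$, and let $\gamma_s$ be a small loop around $s$. If a component of $f^{-1}(s)$ has multiplicity $e$, then $\rho_S(\gamma_s)^e=1$. Give $s$ the multiplicity equal to the order of $\rho_S(\gamma_s)$. This makes $f(X^\circ)$ an orbicurve through which $\rho$ factors. \qed

\subsection{Proof of Corollary \ref{COR:C}}
The variety $\Hom(\pi_1(X^\circ),G)$ has finitely many irreducible components. It suffices to treat one component $R$ containing a Zariski dense representation $\rho_0$. Let $\rho$ be a very general point of $R$.

For each $G$-module, the linear span of the image of $\rho$ in its endomorphism algebra has dimension at least that of the span of the image of $\rho_0$, by semicontinuity. The latter span is that of $G$. So no nonzero matrix coefficient of $G$ vanishes on the image of $\rho$, and $\rho$ is Zariski dense.

If $\rho$ is quasi-unipotent at infinity, then the characteristic polynomials of the local monodromies are constant on $R$, since there are only countably many possibilities for them. We then require $M$ to be a multiple of the orders of their roots.

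Otherwise, Theorem \ref{THM:A} factors $\rho$ through a fibration with base of dimension $r(\fg)\le\min(e,\rank G)$. An element of $\pi_1(X^\circ)$ killed by the very general point $\rho$ is killed by every point of $R$. So all the representations in $R$ factor through this same fibration. \qed

\subsection{Proof of Corollary \ref{COR:D}}
A nonzero class in $H^1(X^\circ,V)$ defines a representation in the affine group of $V$ which has no fixed point. Let $G$ be the Zariski closure of its image. The translations in $G$ form a subspace of $V$ which is stable under monodromy.

If this subspace were zero, $G$ would act faithfully and irreducibly on the vector space $V$. It would then be reductive, and its affine action would have a fixed point. So $G$ contains all translations, and $V$ is a submodule of $\fg$.

Since $\fg/V\subset\mathrm{End}(V)$, we have $r(\fg)=r(V)$. Since $\fg/\fn$ is quasi-unipotent at infinity and the irreducible local system $V$ is not, we have $V\subset\fn$. Lemma \ref{L:lower} and Theorem \ref{THM:B} give
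\[
r(V)\le\ed(V)\le\ed(\fn)=r(V)\le\rank G\le\rank V . \qed
\]

\subsection{Proof of Theorem \ref{THM:E}}
Suppose that the monodromy is not quasi-unipotent at infinity, and let $f:U\to S$ and $\rho_S$ be given by Theorem \ref{THM:A}. On a smooth algebraic variety, monodromy is an equivalence of tensor categories between regular flat connections and local systems \cite{Deligne}. Hence it is also an equivalence for principal bundles.

It follows that $\rho_S$ is the monodromy of a Riccati foliation $\mathcal H_S$ with regular singularities on an algebraic $\P^q$-bundle $P\to S$, and that $f^*(P,\mathcal H_S)$ is algebraically isomorphic to $(U\times\P^q,\mathcal H)$. This gives a rational map $\Phi:X\times\P^q\dashrightarrow P$ such that $\mathcal H=\Phi^*\mathcal H_S$ and $\mathcal F=(\Phi\circ\sigma)^*\mathcal H_S$. We have $\dim S=r(\fg)\le\rank G\le q$.

If $\mathcal H$ were induced from a base of smaller dimension, its monodromy would factor through that base. Theorem \ref{THM:A} excludes this. \qed

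\section{Examples}\label{S:examples}

\begin{example}\label{E:Burau}
Let $n\ge2$ and let $t$ be transcendental. The reduced Burau representation with parameter $t$ of the pure braid group on $n+1$ strands has rank $n$. Its projectivization is a representation $\pi_1(M_{0,n+2})\to\mathrm{PGL}_n(\C)$, the monodromy of a Lauricella hypergeometric system. It is well known to be Zariski dense.

For $2\le j\le n$, the full twist on the first $j$ strands is a small loop around a boundary divisor $D_j$ of $\overline M_{0,n+2}$. It acts by $t^j$ on a subspace of dimension $j-1$ and trivially on the quotient. These subspaces are nested, and the $n-1$ divisors $D_j$ meet at a point. The eigenvalues on $\fg$ of the $n-1$ loops are therefore independent, and $r(\fg)=n-1$.

A general complete intersection of dimension $r$, with $1\le r\le n-1$, has the same monodromy group. It meets $D_2\cap\dots\cap D_{r+1}$ transversely, so its rank at infinity is $r$. Thus every value allowed by Theorem \ref{THM:A} occurs for $\mathrm{PGL}_n(\C)$.
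\end{example}

\begin{example}\label{E:Shimura}
Let $X^\circ$ be a smooth Hilbert modular variety of dimension $d$, and let $\rho$ be one of its tautological representations in $\mathrm{PSL}_2(\C)$. Then $r(\fg)=0$ while $\ed(\fg)=d$. So quasi-unipotent representations must be excluded from Theorem \ref{THM:A}, and $\ed(\fn)$ cannot be replaced by $\ed(\fg)$ in Theorem \ref{THM:B}.
\end{example}

\begin{example}\label{E:flat}
The following surface appears in \cite{Totaro} and \cite{LPT}. Let $L$ be a nontorsion line bundle of degree zero on a projective curve $C$. Let $X=\P(L\oplus\mathcal O_C)$, and let $D$ be the union of the two natural sections. Then $X^\circ$ is homeomorphic to $C\times\C^*$. It carries a rank one local system $V$ with monodromy of infinite order around both sections, so that $r(V)=1$ and $N=G=\C^*$.

An irreducible curve in $X$, not contained in $D$, on which $V$ has finite monodromy must be disjoint from $D$. Such a curve dominates $C$ and trivializes $L$, which is impossible because $L$ is not torsion. Hence $\ed(V)=2$. So Theorem \ref{THM:B} fails for the representation itself even when $N=G$, and the hypothesis on $H^1$ in Corollary \ref{COR:D} is necessary.
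\end{example}

\end{document}
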